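\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator*{\Av}{Av}

\begin{document}

\title[Decay and saturation of the quantum Loschmidt echo]{Lyapunov decay and saturation of the quantum Loschmidt echo on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the overlap between a solution of the semiclassical Schr\"odinger equation and its perturbation by a potential $\eps V$. On any compact manifold, for any Morse function $V$ and for $\eps\gg\sqrt\hbar$, its mean over every unit time interval tends to zero, uniformly in the initial data. On a compact hyperbolic surface, for a smooth Gaussian potential and $\hbar^{1-\delta}\le\eps\le\hbar^{1/2+\delta}$, we prove the Lyapunov law of Jalabert and Pastawski, with an exact constant and past twice the Ehrenfest time. We also show that the echo of every eigenfunction falls in logarithmic time to the optimal level $\hbar^{2-o(1)}/\eps$, and that the perturbed solution is then bounded pointwise by $\hbar^{-o(1)}$.
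\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed connected Riemannian manifold and let $V\in\mathcal C^\infty(M,\IR)$. For $0<\hbar\le1$ and $0<\eps=\eps_\hbar\le1$, set
$$P_0:=-\frac{\hbar^2\Delta_g}{2},\qquad P:=P_0+\eps V,\qquad U_0(t):=e^{-itP_0/\hbar},\qquad U(t):=e^{-itP/\hbar}.$$
The \emph{quantum Loschmidt echo} of a normalized state $\psi\in L^2(M)$ is
$$\F(\psi,t):=|\la U_0(t)\psi,U(t)\psi\ra|^2 .$$
Peres~\cite{Pe} proposed it as a quantum substitute for sensitivity to initial conditions. Three predictions are central to the physics literature on this quantity, which is surveyed in~\cite{GPSZ}.
\begin{enumerate}
\item[(I)] \emph{Decay}~\cite{Pe}. The echo becomes small, whatever the classical dynamics.
\item[(II)] \emph{Lyapunov regime}~\cite{JP,CPJ}. Suppose that the dynamics is chaotic, and that the perturbation is classically weak but strong at the quantum level. Then the echo of a coherent state, averaged over a random potential, decays exponentially. The rate is the classical Lyapunov exponent and does not depend on $\eps$.
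\item[(III)] \emph{Saturation}~\cite{Pe}. For chaotic dynamics, the echo falls to a very low value, the inverse of the number of accessible states.
\end{enumerate}

Mathematical results are scarce. Coherent states were studied below the Ehrenfest time in~\cite{BS,CR}, and integrable systems in~\cite{MR,RU}. The closest work is that of Rivi\`ere~\cite{Ri}, which builds on~\cite{ER}. It deals with hyperbolic surfaces, a generic $V$, $\eps\geq\hbar^\nu$ with $\nu<1/2$, and data in a spectral window of width $\cO(\hbar)$. It shows that $\F\le c<1$ at suitable times of order $|\log\eps|$, and on average over longer intervals. Whether the echo tends to zero, and at what rate, was left open. More recently, the random phases created by weak disorder have been used in~\cite{IV1,IV2,Mo}, for times which are at most a small multiple of $|\log\hbar|$.

In this article we prove (I) on every compact manifold for $\eps\gg\sqrt\hbar$, and we prove (II) and (III) on compact hyperbolic surfaces.

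\section{Statement of the main results}

\subsection{Decay for all initial data}

The first result is deterministic and holds on all time scales.

\begin{theo}\label{t:decay}
Suppose that, along every geodesic, the set of times at which $dV=0$ has measure zero. Let $0<E_1<E_2$ and suppose that $\eps/\sqrt\hbar\to+\infty$. Then
$$\lim_{\hbar\to0}\ \sup_{\psi,I}\ \frac1{|I|}\int_I\F(\psi,t)\,dt=0,$$
where $\psi$ runs over the normalized states in the range of $\mathbf 1_{[E_1,E_2]}(P_0)$, and $I$ over all bounded intervals of $\IR$ with $|I|\ge1$.
\end{theo}

\begin{rema}
Every Morse function is admissible, and so is every potential satisfying the condition $\mathcal C_V=\emptyset$ of~\cite{Ri}. Thus the constant $c<1$ in the time averaged estimate of~\cite{Ri} can be replaced by $0$. The threshold $\sqrt\hbar$ is sharp: for a coherent state, Duhamel's formula gives $\F\ge1-Ct\eps/\sqrt\hbar$ on $[0,1]$.
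\end{rema}

\subsection{The Lyapunov regime}

Let now $M=\Gamma\backslash\IH$ be a compact oriented surface of curvature $-1$. Let $G^t$ be the geodesic flow, whose Lyapunov exponent on $S^*M$ is $1$, and let $L$ be the Liouville probability measure. We identify vectors and covectors. Let $(e_j)_{j\ge1}$ be a real orthonormal eigenbasis of $-\Delta_g$, ordered by eigenvalue, and let $\omega_j$ be independent standard Gaussian variables. We take
\begin{equation}\label{e:V}
V:=\sum_{j\ge1}\mathsf c_j\omega_je_j,\qquad C^{-1}e^{-C(\log j)^{3/2}}\le\mathsf c_j=\cO(j^{-\infty}).
\end{equation}
This potential is almost surely smooth, and it depends neither on $\hbar$ nor on time. Initial data are always deterministic. We fix $0<\delta\le1/4$ and assume that
\begin{equation}\label{e:eps}
\hbar^{1-\delta}\le\eps\le\hbar^{1/2+\delta}.
\end{equation}
Given $\rho=(x_0,\xi_0)\in S^*M$, take normal coordinates $y$ at $x_0$ with $\xi_0=dy_1$. The coherent state $\psi_\rho$ is the function $(\pi\hbar)^{-1/2}e^{iy_1/\hbar-|y|^2/2\hbar}$, multiplied by a fixed cutoff and normalized. As in~\cite{ER,Ri}, up to a constant factor, we set
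$$f_v(x,\xi):=g_x^*(d_xv,\xi^\perp),\qquad\beta_v(\rho):=\int_0^{+\infty}e^{-s}f_v(G^{-s}\rho)\,ds ,$$
where $\xi^\perp$ is $\xi$ rotated by $\pi/2$. The function $\varsigma(\rho):=(\IE\,\beta_V(\rho)^2)^{1/2}$ is continuous and positive by lemma~\ref{l:beta}.

\begin{theo}\label{t:lyap}
Assume \eqref{e:V} and \eqref{e:eps}, let $K,\eta>0$, and set
$$\Lambda:=\frac{\sqrt\hbar}{\eps}\,e^{-t}.$$
The following holds as $\hbar\to0$, uniformly in $\eps$, $t$ and $\rho\in S^*M$.
\begin{enumerate}
\item If $0\le t\le K|\log\hbar|$, then $\IE\,\F(\psi_\rho,t)\le\hbar^{-\eta}(\Lambda+\hbar)$.
\item If $\hbar^{1-\eta}\le\Lambda\le\hbar^\eta$, then $\IE\,\F(\psi_\rho,t)\ge c\Lambda$ for a constant $c>0$, and
$$\int_{S^*M}\IE\,\F(\psi_\rho,t)\,dL(\rho)=\left(\sqrt2\int_{S^*M}\frac{dL}{\varsigma}+o(1)\right)\frac{\sqrt\hbar}{\eps}\,e^{-t}.$$
\end{enumerate}
\end{theo}

\begin{rema}
Part (2) holds up to the time $(\frac12-\eta)|\log\hbar|+|\log\eps|$. For $\eta<\delta$, this is between two and three times the Ehrenfest time $\frac12|\log\hbar|$. On a flat torus, by contrast, Duhamel's formula gives $\F\ge1-C(1+t)^2\eps/\sqrt\hbar$ for coherent states, so under~\eqref{e:eps} there is no decay at logarithmic times.
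\end{rema}

\subsection{Saturation}

A family of normalized states is called \emph{narrow} if
\begin{equation}\label{e:narrow}
\|(P_0-\tfrac12)^n\psi\|\le C_n\hbar^{n/2}\quad\text{for every }n.
\end{equation}
Coherent states are narrow. So are the \emph{spectral clusters}, that is, the normalized states in the range of $\mathbf 1_{[1/2-R\hbar,1/2+R\hbar]}(P_0)$ with $R$ fixed.

\begin{theo}\label{t:sat}
There exists $C_0$, depending only on $M$, with the following property. Assume \eqref{e:V} and \eqref{e:eps}, and let $K,\eta>0$. For $\hbar$ small enough and $C_0|\log\hbar|\le t\le K|\log\hbar|$:
\begin{enumerate}
\item every coherent state satisfies $\IE\,\F(\psi_\rho,t)\le\hbar^{3/2-\eta}$;
\item every spectral cluster satisfies $\IE\,\F(\psi,t)\le\hbar^{2-\eta}/\eps$;
\item if $\psi$ is narrow, then with probability $1-\cO(\hbar^\infty)$, simultaneously for all such $t$,
$$\F(\psi,t)\le\hbar^{1-\eta}\qquad\text{and}\qquad\|U(t)\psi\|_{L^\infty}\le\hbar^{-\eta}.$$
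\end{enumerate}
\end{theo}

\begin{rema}
By the Weyl law, $\hbar^{-3/2}$ and $\eps\hbar^{-2}$ are the numbers of states in energy windows of widths $\sqrt\hbar$ and $\eps$. So (1) and (2) give the levels predicted in (III). The second one is the lowest level that an eigenfunction can sustain. Indeed, most of its spectral mass for $P$ is carried by $\cO_V(\eps\hbar^{-2})$ eigenvalues, so the mean of its echo over all times is at least $c_V\hbar^2/\eps$. The $L^\infty$ bound is optimal up to $\hbar^{-\eta}$. For comparison, the bound $\hbar^{-5/14-\eta}$ is obtained in~\cite{IV2} for eigenfunctions propagated during a fixed time under a random pseudodifferential perturbation.

We do not determine the crossover of the echo of coherent states between the levels $\hbar$ and $\hbar^{3/2}$, and we do not prove theorems~\ref{t:lyap} and~\ref{t:sat} for a prescribed potential.
\end{rema}

\subsection{Organization of the article}

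Section~\ref{s:geom} contains four lemmas on geodesic segments. In section~\ref{s:semi}, we write the propagator as a sum over such segments. In section~\ref{s:random}, we show that the random phase of a segment is correlated with those of only $\hbar^{-o(1)}$ homotopy classes, for any multiple of the Ehrenfest time. This replaces the diagonal approximation of~\cite{JP}. Theorem~\ref{t:lyap} is proved in section~\ref{s:lyap}, and the proof of theorem~\ref{t:sat} is completed in section~\ref{s:sat}. Section~\ref{s:strong} proves theorem~\ref{t:decay} and is independent of the others.

In sections~\ref{s:geom} to~\ref{s:sat}, we fix $0<\kappa<\min\{\delta,\eta\}/100$ and write
$$\ell:=|\log\hbar|,\qquad\sigma:=\eps/\hbar,\qquad w:=\hbar^{1/2-\kappa},\qquad r:=e^{-\ell^{3/5}} .$$
Thus $\hbar^{-\delta}\le\sigma\le\hbar^{-1/2+\delta}$, $r=\hbar^{o(1)}$ and $\ell=r^{-o(1)}$. There is nothing to prove when $\Lambda>1$, so we assume $\Lambda\le1$, which gives $\delta\ell\le t\le K\ell$. We fix a constant $c_0>0$ much smaller than $1$ and than the injectivity radius, and $\chi\in\mathcal C_c^\infty((-2,2),[0,1])$ equal to $1$ on $[-1,1]$.

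A quantity is \emph{negligible} if it is $\cO(\hbar^N)$ for any prescribed $N$, once the expansions have been taken to a high enough order. Pointwise estimates involving $V$ are understood on the event $\|V\|_{\mathcal C^n}\le\ell$, with $n$ large in terms of $N$. By Fernique's theorem, the complement has probability $\cO(e^{-c\ell^2})$. All our quantities are bounded by polynomials in $\hbar^{-1}$ and $\|V\|_{\mathcal C^n}$, so the complement contributes negligibly to expectations.

\section{Geodesic segments on hyperbolic surfaces}\label{s:geom}

For $x,y\in\IH$ and $0\le\tau\le1$, let $z_\tau(x,y)$ be the point at distance $\tau d(x,y)$ from $y$ on the segment from $y$ to $x$.

\begin{lemm}\label{l:smooth}
The covariant derivatives of $(x,y)\mapsto z_\tau(x,y)$ of any given order are bounded, uniformly in $x$, $y$ and $\tau$.
\end{lemm}

\begin{proof}
In the hyperboloid model, with $d=d(x,y)$, one has
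$$z_\tau=\frac{\sinh(\tau d)}{\sinh d}\,x+\frac{\sinh((1-\tau)d)}{\sinh d}\,y .$$
The coefficients are smooth functions of $d^2$, which settles the case $d\le1$. For $d\geq1$, the derivatives of $d$ are bounded. Place the point $z_\tau$ under consideration at the vertex of the hyperboloid. Then $x$ and its derivatives are $\cO(e^{(1-\tau)d})$, while its coefficient and the derivatives of that coefficient are $\cO(e^{-(1-\tau)d})$. The second term is similar.
\end{proof}

A \emph{path} is a geodesic segment of $\IH$ whose length lies in $[t-1,t+1]$. If two paths from $y$ and $y'$ meet at their common end $x$ with angle $\alpha$, the law of cosines gives
\begin{equation}\label{e:angle}
\alpha+e^{-t}\asymp e^{d(y,y')/2-t}.
\end{equation}
In particular, $\alpha+e^{-t}$ changes by a bounded factor when $x,y,y'$ move by bounded amounts.

\begin{lemm}\label{l:count}
There exist $c>0$ and $C_0\ge2$ such that the following holds for $0<\alpha_\pm\le c$.
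\begin{enumerate}
\item Consider two paths with the same end and with lengths differing by at most $c$. Suppose that their initial vectors are $\alpha_-$-close in $S^*M$, that their final vectors are $\alpha_+$-close, and that $e^t\alpha_-\alpha_+\le c^2$. Then their origins are $c_0$-close in $\IH$.
\item Fix unit vectors $\xi_-$ at $y$ and $\xi_+$ at $x$, and an interval $J\subset[t-1,t+1]$ of length $\cO(w)$. Let $\mathcal N$ count the $\gamma\in\Gamma$ for which the segment from $\gamma y$ to $x$ has length in $J$, initial vector $\alpha_-$-close to $\gamma\xi_-$, and final vector $\alpha_+$-close to $\xi_+$. Then $\mathcal N\le C(1+e^t\alpha_-\alpha_+)$. If $\alpha_\pm\ge\hbar$ and $t\ge C_0\ell$, then $\mathcal N\le Ce^t\alpha_-\alpha_+w$.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), choose $s\in[0,t]$ with $\alpha_-e^s\le c$ and $\alpha_+e^{t-s}\le c$. Flowing forward from the origins up to time $s$, and backward from the ends, we see that the projections of the paths stay $\cO(c)$-close in $M$. The lifts have the same end, so they stay close too.

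For the first bound in (2), divide the ranges of initial and final directions so as to get $\cO(1+e^t\alpha_-\alpha_+)$ boxes to which (1) applies. Each box contains at most one $\gamma$.

The second bound follows from the mixing argument of Margulis, see~\cite{EM}. View $\xi_\pm$ as elements $g_\pm$ of $PSL_2(\IR)$. We count the $\gamma$ such that $g_-^{-1}\gamma g_+$ belongs to a box with sides $\cO(\alpha_-),\cO(w),\cO(\alpha_+)$ in Cartan coordinates. Multiplication on either side by an element $\hbar$-close to the identity changes these coordinates by $\cO(\hbar)$. The box $\mathcal S$ enlarged in this way has Haar measure $\cO(e^t\alpha_-\alpha_+w)$. Let $\phi_\pm\ge0$ be bump functions on $S^*M$ of integral one, at scale $\hbar$ around $\Gamma g_\pm$. By unfolding,
$$\mathcal N\le C\int_{\mathcal S}\int_{S^*M}\phi_-(z)\phi_+(zg)\,dL(z)\,dg .$$
The geodesic flow is exponentially mixing for smooth observables~\cite{Ra}, so the inner integral is $1+\cO(\hbar^{-C}e^{-c't})$ with $C,c'>0$ depending only on $M$. This is bounded when $t\ge C_0\ell$.
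\end{proof}

The next lemma bounds the number of ways of reconnecting geodesics at their close encounters, a phenomenon identified by Sieber and Richter~\cite{SR}. Paths are parametrized by arc length and extended when necessary.

\begin{lemm}\label{l:shadow}
Fix $k\ge1$. Let $p_1,\dots,p_k$ be paths, and let $\mathcal T\subset M$ be the $2r$-neighborhood of the union of their projections.
\begin{enumerate}
\item If a path $q$ projects into $\mathcal T$, then each of its tangent vectors is $C\ell r$-close in $S^*M$ to some $\pm\dot p_i(s)$, with $-3\le s\le t+4$.
\item The ends of all such paths $q$ with origin in a given unit ball are covered by $r^{-o(1)}$ unit balls.
\end{enumerate}
\end{lemm}

\begin{proof}
A unit arc of $q$ is covered by the $2r$-neighborhoods of $\cO(\ell)$ lifts of unit arcs of the $p_i$. One of these neighborhoods contains two points of the arc at distance at least $c/\ell$. The two geodesics are then $C\ell r$-close, together with their directions, along the whole arc. This proves (1).

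Fix a small $c>0$ and choose $\cO(\ell)$ vectors, spaced by $c$, along the orbits $\pm\dot p_i$. Let $T=\frac12\log(1/r)$. By (1), each $\dot q(jT)$ is $C\ell r$-close to $G^{\tau}\zeta_j$, for one of the chosen vectors $\zeta_j$ and some $|\tau|\le c$. For $0\le s\le T$, the point $q(jT+s)$ is then within $c+C\ell\sqrt r\le2c$ of the base point of $G^s\zeta_j$. Two paths with the same sequence $(\zeta_j)$ and with $c$-close origins therefore stay $4c$-close in $M$, hence in $\IH$. The number of sequences is at most
$$(C\ell)^{1+(t+1)/T}=e^{\cO(\ell^{2/5}\log\ell)}=r^{-o(1)}.\qedhere$$
\end{proof}

Call $\rho\in S^*M$ \emph{recurrent} if $d(G^s\rho,\pm G^{s'}\rho)\le r^{1/3}$ for some sign and some $s,s'\in[-3,t+4]$ with $s'-s\ge c_0$. Here $d$ is the Sasaki distance.

\begin{lemm}\label{l:rec}
The set of recurrent vectors has measure $\cO(\ell^2r^{1/3})$.
\end{lemm}

\begin{proof}
Flowing backward for a time less than $1$, we may take $s$ to be an integer, at the cost of replacing $r^{1/3}$ by $Cr^{1/3}$. Fix $c\ll c_0$. By invariance of $L$, it suffices to show, for each $\tau\ge c_0$, that
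$$\{\rho:\ d(G^{s'}\rho,\pm\rho)\le Cr^{1/3}\text{ for some }s'\in[\tau,\tau+c]\}$$
has measure $\cO(r^{1/3})$. Take two points of this set, with the same sign, at distance $u$ along an unstable arc of length $ce^{-\tau}$. The unstable direction is orthogonal to the flow, so the two corresponding points $G^{s'}\rho$ are at distance at least $e^{-c_0/2}e^\tau u$. They are also at distance at most $u+2Cr^{1/3}$. Hence $u\le C'e^{-\tau}r^{1/3}$. The set thus fills a proportion $\cO(r^{1/3})$ of every such arc, and we conclude by invariance of $L$ under the horocycle flow.
\end{proof}

\section{Reduction to classical dynamics}\label{s:semi}

\subsection{A parametrix}

To the segment $p$ from $y$ to $x$, we associate the measure on $M$
$$m_p(v)=m_{x,y}(v):=t\int_0^1v(z_\tau(x,y))\,d\tau ,$$
and we write $S(x,y):=m_{x,y}(V)$. By lemma~\ref{l:smooth}, each derivative of $S$ is $\cO(\ell^2)$. The following construction is that of Hadamard and Van Vleck, carried out on the universal cover as in~\cite{Be}. Functions on $M$ are identified with their lifts.

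\begin{prop}\label{p:param}
If $\psi$ is narrow, then $U(t)\psi=\int_\IH\mathcal K(\cdot,y)\psi(y)\,dy$ up to a negligible error in $L^2(M)$, where, with $d=d(x,y)$,
$$\mathcal K(x,y)=\frac1{2\pi i\hbar t}\Big(\frac d{\sinh d}\Big)^{1/2}\chi\Big(\frac{d-t}w\Big)\,e^{\frac{id^2}{2\hbar t}}\,e^{-i\sigma S(x,y)}\,b(x,y).$$
The amplitude $b$ is $\Gamma$-invariant, it is a polynomial in $V$ of degree independent of $\hbar$, and $b-1$ is $\cO(\hbar^\delta)$ together with its derivatives.
\end{prop}

\begin{proof}
Let the time $s$ vary in $(0,t]$, and define $S$ with $s$ in place of $t$. Set $\Theta=\sinh d/d$, $D=\partial_s+\frac ds\partial_d$ in polar coordinates around $y$, and
$$A=(2\pi i\hbar s)^{-1}\Theta^{-1/2}e^{id^2/2\hbar s}e^{-i\sigma S}.$$
Since $DS=V(x)$, a direct computation gives
$$(i\hbar\partial_s-P)(Ab)=A\Big(i\hbar Db+\frac{\hbar^2}2\mathcal Lb\Big),\qquad\mathcal L:=\Theta^{1/2}e^{i\sigma S}\,\Delta_x\,e^{-i\sigma S}\Theta^{-1/2}.$$
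We take $b=b_0+\dots+b_n$, with $b_0=1$ and
$$b_{j+1}(s,x,y)=\frac{i\hbar s}2\int_0^1(\mathcal Lb_j)(\tau s,z_\tau(x,y),y)\,d\tau,$$
so that $(i\hbar\partial_s-P)(Ab)=\frac{\hbar^2}{2}A\mathcal Lb_n$. Each $b_j$ is a polynomial of degree at most $2j$ in $V$. By lemma~\ref{l:smooth}, $b_j$ and its derivatives are $\cO((s\hbar\sigma^2)^j\ell^{C})$, and $\hbar\sigma^2\le\hbar^{2\delta}$.

To localize in $d$, let $\Phi=d^2/2s$ and $q=(d^2/s^2-1)/2$. In the variable $y$, one has
$$e^{i\Phi/\hbar}a=(P_0-\tfrac12)\Big(e^{i\Phi/\hbar}\frac aq\Big)+e^{i\Phi/\hbar}\Big(i\hbar\nabla\Phi\cdot\nabla+\frac{i\hbar}2\Delta\Phi+\frac{\hbar^2}2\Delta\Big)\frac aq .$$
Suppose that $a$ is supported in $|d-s|\ge w$ and loses at most $\hbar^{-1/2}$ per derivative. By \eqref{e:narrow}, each use of this identity in $\int e^{i\Phi/\hbar}a\psi\,dy$ gains a factor $\sqrt\hbar(1+|q|)^{1/2}/|q|$.

Now multiply $Ab$ by $\chi(d/3K\ell)$ and integrate against $\psi$. The result is a function on $M$, which tends to $\psi$ as $s\to0$ by stationary phase. The term containing $\mathcal Lb_n$ is negligible for large $n$, because the domain of integration has volume $\cO(\hbar^{-6K})$. The terms containing derivatives of the cutoff are supported in $d\ge3s$, where the above gain is $\cO(\sqrt\hbar\,s/d)$, so they are negligible uniformly in $s$. By Duhamel's formula, we have approximated $U(t)\psi$. Finally, for $s=t$ and $|d-t|\ge w$ the gain is $\cO(\ell\hbar^\kappa)$, which allows us to insert $\chi((d-t)/w)$.
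\end{proof}

\subsection{Orthogonality of wave fronts}

Given $y,y'\in\IH$, write $d=d(\cdot,y)$, $d'=d(\cdot,y')$, $S=S(\cdot,y)$ and $S'=S(\cdot,y')$. Let $\alpha$ be the angle between $\nabla d$ and $\nabla d'$.

\begin{lemm}\label{l:orth}
Let $1\le\lambda\le\sigma$. Let $a$ be supported in a ball of radius $c_0$, with $|\nabla^ja|\le C_j\ell^{C_j}\lambda^j$. Then
$$\int_\IH a\;\chi\Big(\frac{d-t}w\Big)\chi\Big(\frac{d'-t}w\Big)\,e^{\frac{i(d^2-d'^2)}{2\hbar t}}\,dx$$
is negligible if $|\alpha|\ge\lambda\hbar^{1-\kappa}+e^{-t}$ on the support of the integrand. The same holds with an additional factor $e^{-i\sigma(S-S')}$.
\end{lemm}

\begin{proof}
As $c_0$ is small, either $|\alpha|\ge1/4$ on the whole ball or $|\alpha|\le1/2$ on it. In the first case the phase is nonstationary, and the other factors lose at most $\hbar^{-1/2}$ per derivative.

In the second case, we integrate along a circle $d=\mathrm{const}$, with arc length $u$. Let $\alpha_1$ be the value of $|\alpha|$ at a point of the circle in the support. With a suitable orientation,
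$$\partial_ud'=\sin\alpha,\qquad\partial_u\alpha=\coth d'\cos\alpha-\coth d=\cO(\alpha^2+e^{-2t}).$$
On the arc of length $\asymp c_0$ under consideration, it follows that $|\alpha|\asymp\alpha_1$, and that all derivatives of $\alpha$ and $d'$ are $\cO(\alpha_1)$. The phase $-d'^2/2t$ thus has a first derivative of size $\asymp\alpha_1$, and higher derivatives $\cO(\alpha_1)$. The other factors lose at most $\lambda+\alpha_1\hbar^{-1/2}$ per derivative, up to powers of $\ell$. Each integration by parts gains $\hbar\lambda/\alpha_1+\sqrt\hbar\le2\hbar^\kappa$, up to such powers.

For the additional factor, let $\rho$ be the final vector of the segment from $y$ to $x$. Then
$$\partial_uS=\pm\frac td\int_0^d\frac{\sinh(d-s)}{\sinh d}\,f_V(G^{-s}\rho)\,ds .$$
The same formula with $d',\rho'$ gives $\partial_uS'$ up to $\cO(\ell^2\alpha_1)$. One has $d(G^{-s}\rho,G^{-s}\rho')\le C\alpha_1e^s$ and $|d-d'|\le C(w+\alpha_1)$, so $|\partial_u(S-S')|\le\ell^C(\alpha_1+w)$. All higher derivatives are $\cO(\ell^2)$. By interpolation, any fixed number of them are $\cO(\hbar^{-\kappa}(\alpha_1+w))$. Since $\sigma\hbar^{-\kappa}(\alpha_1+w)\le\alpha_1\hbar^{-1/2}+1$, the additional factor obeys the same bounds as the others.
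\end{proof}

\section{Random perturbations of the action}\label{s:random}

For a real distribution $m$ on $M$, set $\|m\|_*^2:=\IE\,m(V)^2=\sum\mathsf c_j^2m(e_j)^2$. Let $B$ be a polynomial in $V$ of degree at most $n$. Then
\begin{equation}\label{e:gauss}
\big|\IE\big[B\,e^{-i\sigma m(V)}\big]\big|\le C_n(\IE|B|^2)^{1/2}\,e^{-\sigma^2\|m\|_*^2/4}.
\end{equation}
Indeed, by the Hermite expansion, the projection of $e^{-i\sigma m(V)}$ on these polynomials has squared norm $e^{-z}\sum_{j\le n}z^j/j!$, where $z=\sigma^2\|m\|_*^2$. In our applications, \eqref{e:gauss} is therefore negligible as soon as $\|m\|_*\ge\ell/\sigma$.

We call two $k$-tuples of paths $(p_i)$ and $(q_i)$ \emph{resonant} if $\|\sum m_{p_i}-\sum m_{q_i}\|_*\le2\ell/\sigma$.

To bound $\|m\|_*$ from below, we use Gevrey test functions. Suppose that $0<\tau\le1/2$ and that $\|\Delta^nv\|\le C^{n+1}\tau^{-2n}(2n)!^2$ for all $n$. Then $|\la e_j,v\ra|\le C'e^{-c(\tau^2j)^{1/4}}$ by the Weyl law. Splitting $\sum|\la e_j,v\ra|^2\mathsf c_j^{-2}$ at $j=\tau^{-4}$ and using \eqref{e:V}, we get
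\begin{equation}\label{e:gevrey}
|m(v)|\le e^{C|\log\tau|^{3/2}}\|m\|_* .
\end{equation}
As $M$ is real analytic, this applies to Gevrey bump functions of order $2$ at scale $\tau$, and to their products with fixed analytic functions.

\begin{lemm}\label{l:res}
If $(p_i)$ and $(q_i)$ are resonant, then each $q_j$ projects into the $r$-neighborhood of the union of the projections of the $p_i$.
\end{lemm}

\begin{proof}
Otherwise, take a Gevrey bump function $v\geq0$ at scale $r$, centered at a point of $q_j$ and vanishing on all the $p_i$. By \eqref{e:gevrey},
$$cr\le\sum m_{q_i}(v)-\sum m_{p_i}(v)\le e^{C\ell^{9/10}}\,2\ell/\sigma\le\hbar^{\delta/2},$$
which contradicts $r=\hbar^{o(1)}$.
\end{proof}

\begin{lemm}\label{l:beta}
The distribution $\beta(\rho):v\mapsto\beta_v(\rho)$ depends continuously on $\rho$ for the norm $\|\cdot\|_*$, and $\varsigma(\rho)=\|\beta(\rho)\|_*>0$.
\end{lemm}

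\begin{proof}
Continuity follows from dominated convergence. As all the $\mathsf c_j$ are positive, it remains to check that $\beta(\rho)\neq0$. Take Fermi coordinates $(x_1,x_2)$ along a short arc of the backward orbit of $\rho$. Let $v_n=\phi(x_1)\,x_2\,\chi(nx_2)$, where $\phi\ge0$ is a bump function. The differentials $dv_n$ are uniformly bounded. They converge to $\phi\,dx_2$ on the arc and to $0$ elsewhere. The orbit crosses the arc transversally at countably many times. When it runs along the arc, it does so always in the same direction, since $G^s\rho'=-\rho'$ would give $G^{s/2}\rho'=-G^{s/2}\rho'$. Hence $\beta_{v_n}(\rho)$ has a nonzero limit.
\end{proof}

Fix $\rho=(x_0,\xi_0)$, lifted to $\IH$, and let $\rho_\theta$ be its rotation by the angle $\theta$. Let $m_\theta$ be the measure of the path of length $t$ issued from $\rho_\theta$. Then
$$\partial_\theta m_\theta(v)=\int_0^t\sinh s\;f_v(G^s\rho_\theta)\,ds=\sinh t\,\big(\beta_v(G^t\rho_\theta)+\cO(e^{-t}\|v\|_{\mathcal C^1})\big).$$
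Write $u=|\theta-\theta'|\sinh t$ for the arc length on the wave front. By lemma~\ref{l:beta} and compactness, there is $u_*>0$ such that
\begin{equation}\label{e:local}
\|m_\theta-m_{\theta'}\|_*\asymp u\ \text{ if }u\le u_*,\qquad\|m_\theta-m_{\theta'}\|_*=(\varsigma(G^t\rho_\theta)+o(1))\,u\ \text{ if }u=o(1).
\end{equation}
By lemmas~\ref{l:res} and~\ref{l:shadow}, the $\theta'$ which are resonant with $\theta$ correspond to $r^{-o(1)}$ arcs of length $u_*$. Applying \eqref{e:local} in each of them, we obtain:
\begin{equation}\label{e:partners}
\{\theta'\text{ resonant with }\theta\}\ \text{ is covered by $r^{-o(1)}$ intervals of length }e^{-t}/\sigma .
\end{equation}

\section{The Lyapunov regime}\label{s:lyap}

Let $(\varrho,\theta)$ be polar coordinates at $x_0$, with $\theta=0$ in the direction $\xi_0$. Let $\tilde\psi$ be the lift of $\psi_\rho$ near $x_0$, restricted to $|y|\le\hbar^{1/2-\kappa/2}$; the rest is negligible. By nonstationary phase in $y$, the integral $\int\mathcal K(x,y)\tilde\psi(y)dy$ is negligible if $|\theta|\ge w/2$ or $|\varrho-t|\ge w/2$. Up to a negligible error, we thus have
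\begin{equation}\label{e:u}
U(t)\psi_\rho=\sum_{\gamma\in\Gamma}\mathsf u\circ\gamma^{-1},\qquad\mathsf u(x):=\chi(\theta/w)\int\mathcal K(x,y)\tilde\psi(y)\,dy=\cO(\hbar^{-1/2}e^{-t/2}).
\end{equation}
Note that $e^{-t}/\sigma=\sqrt\hbar\,\Lambda\le w$. In particular, $\chi(\theta/w)$ loses at most $\sigma$ per derivative in $x$.

\subsection{Upper bounds}

With a partition of unity in $\theta$ at scale $e^{-t}/\sigma$, write $\mathsf u=\sum_j\mathsf u_j$. The support of $\mathsf u_j$ has length $\cO(1/\sigma)$ along the wave front and thickness $\cO(w)$. We may view $\mathsf u_j$ as a function on $M$, and
$$\|\mathsf u_j\|^2\le C\hbar^{-1}e^{-t}w/\sigma=C\hbar^{-\kappa}\Lambda .$$
Let $X_j=\la U_0(t)\psi_\rho,\mathsf u_j\ra$. It is an integral of terms $Be^{-i\sigma m_{x,y}(V)}$, with $B$ polynomial in $V$. If $\theta_j$ is the center of the $j$-th piece, then $\|m_{x,y}-m_{\theta_j}\|_*\le C(\ell w+1/\sigma)\le C'/\sigma$. By \eqref{e:gauss}, $\IE X_j\overline{X_{j'}}$ is negligible unless $\theta_j$ and $\theta_{j'}$ are resonant. By \eqref{e:partners}, up to a negligible error,
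\begin{equation}\label{e:diag}
\IE\,\F(\psi_\rho,t)\le r^{-o(1)}\,\IE\sum_j|X_j|^2\le r^{-o(1)}\,\IE\max_j\sum_{j'}|\la\mathsf u_j,\mathsf u_{j'}\ra_{L^2(M)}|.
\end{equation}
The last inequality is Schur's test for the Gram matrix of the $\mathsf u_j$.

The scalar product is the sum over $\gamma$ of $\la\mathsf u_j,\mathsf u_{j'}\circ\gamma^{-1}\ra_{L^2(\IH)}$. We apply lemma~\ref{l:orth} with $\lambda=\sigma$, for fixed $y$ and $y'$, including the random phases in the amplitude. A term is negligible unless the two supports meet at a point where the fronts make an angle at most $\eps\hbar^{-\kappa}+e^{-t}$. In that case, consider the segment from $\gamma x_0$ to the point with coordinates $(t,\theta_j)$. By \eqref{e:angle}, it satisfies the conditions of lemma~\ref{l:count}(2), with length $t+\cO(w)$ and
\begin{equation}\label{e:alphas}
\alpha_-=Cw,\qquad\alpha_+=C(\eps\hbar^{-\kappa}+e^{-t}).
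\end{equation}
For given $j$ and $\gamma$, only $\cO(1)$ values of $j'$ occur. Hence \eqref{e:diag} is at most
$$r^{-o(1)}\hbar^{-\kappa}\Lambda\,(1+e^tw\eps\hbar^{-\kappa})\le\hbar^{-4\kappa}(\Lambda+\hbar).$$
If $t\ge C_0\ell$, it is at most $r^{-o(1)}\hbar^{-\kappa}\Lambda\,e^tw^2\eps\hbar^{-\kappa}\le\hbar^{3/2-5\kappa}$. This proves part (1) of theorems~\ref{t:lyap} and~\ref{t:sat}.

\subsection{Reduction to one wave front}

Assume now that $\hbar^{1-\eta}\le\Lambda\le\hbar^\eta$. Let $\mathsf u^0$ be defined by \eqref{e:u} with $V=0$. With the values \eqref{e:alphas}, one has $e^t\alpha_-\alpha_+\le C(\hbar^{\eta-2\kappa}+w)\to0$. By lemmas~\ref{l:orth} and~\ref{l:count}(1), $\la\mathsf u^0\circ\gamma^{-1},\mathsf u\ra$ is negligible unless $\gamma$ is the identity. So $\la U_0(t)\psi_\rho,U(t)\psi_\rho\ra$ equals $\la\mathsf u^0,\mathsf u\ra_{L^2(\IH)}$ up to a negligible error.

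On the supports, one has $\sigma|S(x,y)-m_\theta(V)|\le C\ell^2\sigma w\le C\ell^2\hbar^{\delta-\kappa}$. We expand the exponential of this difference to a high order. Up to a negligible error, $e^{i\sigma m_\theta(V)}\mathsf u-\mathsf u^0$ is then a polynomial in $V$ of size $\cO(\hbar^{\delta/2}\hbar^{-1/2}e^{-t/2})$. Next, since $e^{-t}\le\hbar^\delta$,
$$\frac{d(x,y)^2}{2t}+y_1=\frac{\varrho^2}{2t}+\Big(1-\frac\varrho t\Big)y_1-\theta y_2+\frac{y_1^2}{2t}+\frac{y_2^2}2+\cO(\hbar^{1+\delta}).$$
The integral defining $\mathsf u^0$ is thus Gaussian to leading order, and
$$|\mathsf u^0|^2\sinh\varrho=\frac{e^{-(\varrho-t)^2/\hbar(1+t^2)}}{\sqrt{\pi\hbar(1+t^2)}}\;\mathsf g(\theta)+\cO(\hbar^{-1+\delta/2}),\qquad\mathsf g(\theta):=\frac{e^{-\theta^2/2\hbar}}{\sqrt{2\pi\hbar}} .$$
We integrate over $|\varrho-t|\le3w$. Up to a negligible error, this gives
\begin{equation}\label{e:deph}
\la U_0(t)\psi_\rho,U(t)\psi_\rho\ra=\int_{|\theta|\le2w}e^{-i\sigma m_\theta(V)}\big(\mathsf g(\theta)+R(\theta)\big)\,d\theta ,
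\end{equation}
where $R(\theta)$ is a polynomial in $V$ and $\IE|R(\theta)|^2\le\hbar^{-1+\delta/2}$. This is a rigorous form of the dephasing representation of~\cite{VH}.

\subsection{The asymptotic formula}

By \eqref{e:gauss} and \eqref{e:partners}, the contribution of $R$ to \eqref{e:deph} has mean square at most $r^{-o(1)}\hbar^{-1+\delta/2}we^{-t}/\sigma\le\hbar^{\delta/4}\Lambda$. The contribution of $\mathsf g$ has mean square
$$Q:=\iint\mathsf g(\theta)\,\mathsf g(\theta')\,e^{-\sigma^2\|m_\theta-m_{\theta'}\|_*^2/2}\,d\theta\,d\theta'\le r^{-o(1)}\Lambda .$$
Therefore $\IE\,\F(\psi_\rho,t)=Q+o(\Lambda)$. Write $Q=Q_1+Q_2$, where $Q_1$ is the integral over $|\theta-\theta'|\sinh t\le u_*$. Both terms are nonnegative.

By \eqref{e:local}, only $|\theta-\theta'|\le C\ell e^{-t}/\sigma\le C\ell\hbar^{1/2+\eta}$ matters in $Q_1$. In this range $\mathsf g(\theta')/\mathsf g(\theta)\to1$, so
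$$Q_1=(1+o(1))\,\frac{\sqrt{2\pi}}{\sigma\sinh t}\int\frac{\mathsf g(\theta)^2}{\varsigma(G^t\rho_\theta)}\,d\theta=(\sqrt2+o(1))\,\Lambda\int\frac{e^{-\theta^2/\hbar}}{\sqrt{\pi\hbar}}\,\frac{d\theta}{\varsigma(G^t\rho_\theta)} .$$
This gives the lower bound $c\Lambda$. Since $L$ is invariant under rotations and under $G^t$, the integral of $Q_1$ over $\rho$ is the main term of theorem~\ref{t:lyap}.

It remains to bound $\int Q_2\,dL$. We claim that $\rho_\theta$ is recurrent whenever $\theta$ is resonant with some $\theta'$ such that $u_*/\sinh t<|\theta-\theta'|\le4w$. Since $w\ll r$, there is $1<s<t$ with $|\theta-\theta'|\sinh s=\sqrt r$. The vector $G^s\rho_{\theta'}$ is $C\sqrt r$-close to $G^s\rho_\theta$. In $\IH$, its base point is at distance $\asymp\sqrt r$ from the geodesic of $\rho_\theta$. On the other hand, by lemmas~\ref{l:res} and~\ref{l:shadow}, it is $C\ell r$-close in $S^*M$ to some $\pm G^{s'}\rho_\theta$. If $|s-s'|<c_0$, this closeness would lift to $\IH$, which is impossible. The claim follows.

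By \eqref{e:partners} and lemma~\ref{l:rec}, we conclude that $\int Q_2\,dL\le r^{1/3-o(1)}\Lambda=o(\Lambda)$. This completes the proof of theorem~\ref{t:lyap}.

\section{Saturation of the echo}\label{s:sat}

\subsection{Moments of matrix elements}

Let $\cP=P\otimes1-1\otimes P$ act on $L^2(M\times M)$, and set
$$\cE(\varphi,\psi):=\big\|\mathbf 1_{|\cP|\le\hbar^{1-\kappa}}\,\varphi\otimes\overline\psi\big\|^2 .$$
For normalized states, this is the probability that independent measurements of the energy $P$ in $\varphi$ and in $\psi$ agree within $\hbar^{1-\kappa}$. Up to a small loss, the next bound is the one that would hold if $U(t)$ acted by independent Haar unitary matrices on the spectral windows of width $\hbar$.

\begin{prop}\label{p:moments}
Let $\psi$ be narrow, let $\varphi$ be a deterministic unit vector, and let $C_0\ell\le t\le K\ell$. For every integer $k\ge1$,
$$\IE|\la\varphi,U(t)\psi\ra|^{2k}\le\hbar^{k(1-5\kappa)}\,\IE\,\cE(\varphi,\psi)^k+\cO(\hbar^\infty).$$
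\end{prop}

\begin{proof}
By proposition~\ref{p:param} and a finite partition of unity, it suffices to treat $\sum_\gamma X_\gamma$, where
$$X_\gamma:=\la\varphi\otimes\overline\psi,\mathcal K_\gamma\ra,\qquad\mathcal K_\gamma(x,y):=\chi_+(x)\chi_-(y)\,\mathcal K(x,\gamma y).$$
Here $\chi_\pm$ are supported in balls of radius $c_0$ of $\IH$, with centers $x_+$ and $y_-$, and we view $\mathcal K_\gamma$ as a function on $M\times M$.

\emph{Step 1: decorrelation.} We expand the $2k$-th power. By \eqref{e:gauss}, the expectation of $\prod_iX_{\gamma_i}\overline{X_{\gamma_i'}}$ is negligible unless some tuple of paths occurring in $(X_{\gamma_i})$ is resonant with some tuple occurring in $(X_{\gamma_i'})$. Fix $(\gamma_i)$. Up to a displacement of size $r$, there are $\cO(r^{-4k})$ choices for the endpoints of the first tuple, and such a displacement moves each path by at most $r$. By lemmas~\ref{l:res} and~\ref{l:shadow}, only $\hbar^{-o(1)}$ tuples $(\gamma'_i)$ contribute. This relation between tuples is symmetric. Hence, up to a negligible error,
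$$\IE\Big|\sum_\gamma X_\gamma\Big|^{2k}\le\hbar^{-o(1)}\,\IE\Big(\sum_\gamma|X_\gamma|^2\Big)^k .$$

\emph{Step 2: the Gram matrix.} One has $\|\mathcal K_\gamma\|^2\le C\hbar^{-2}e^{-t}w$. Apply lemma~\ref{l:orth}, with $\lambda=1$ and with the additional factor, first in $x$ and then in $y$. By \eqref{e:angle}, $\la\mathcal K_\gamma,\mathcal K_{\gamma'}\ra$ is negligible unless the segments from $\gamma y_-$ and $\gamma'y_-$ to $x_+$ have $C\hbar^{1-\kappa}$-close initial vectors and $C\hbar^{1-\kappa}$-close final vectors in $S^*M$. In that case, $d(x,\gamma y)-d(x,\gamma'y)$ varies by $\cO(\hbar^{1-\kappa})$ over the two balls. If the supports meet, the two lengths thus differ by $\cO(w)$. By lemma~\ref{l:count}(2) and Schur's test, every $f\in L^2(M\times M)$ satisfies
$$\sum_\gamma|\la f,\mathcal K_\gamma\ra|^2\le C\,(\hbar^{-2}e^{-t}w)\,(e^t\hbar^{2-2\kappa}w)\,\|f\|^2=C\hbar^{1-4\kappa}\|f\|^2 .$$

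\emph{Step 3: conservation of energy.} Let $\Phi=d^2/2t-\eps S$, evaluated at $(x,\gamma y)$. The identity $DS=V(x)$ and its analogue in $y$ give
$$\tfrac12|\nabla_x\Phi|^2+\eps V(x)-\tfrac12|\nabla_y\Phi|^2-\eps V(y)=\cO(\ell^C\eps^2).$$
Moreover $(\nabla_x\Phi\cdot\nabla_x-\nabla_y\Phi\cdot\nabla_y)\,d=\cO(\ell^C\eps)$. Both estimates hold with derivatives. Consider finite sums of functions $e^{i\Phi/\hbar}a(x,y)\tilde\chi((d-t)/w)$, where $\tilde\chi\in\mathcal C_c^\infty$ and each derivative of $a$ is bounded by a power of $\ell$. Since $\eps^2\le\hbar\le w^2$, this class is stable under $\hbar^{-1}\cP$. Thus $\|\cP^n\mathcal K_\gamma\|\le\ell^{C_n}\hbar^{n-1}$, and $\mathbf 1_{|\cP|>\hbar^{1-\kappa}}\mathcal K_\gamma$ is negligible. We may therefore apply step 2 to $f=\mathbf 1_{|\cP|\le\hbar^{1-\kappa}}\varphi\otimes\overline\psi$, and step 1 concludes the proof.
\end{proof}

\subsection{Spectral clusters}

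\begin{lemm}\label{l:short}
If $\psi$ is a spectral cluster and $0<s\le\hbar^\kappa$, then $\IE|\la\psi,U(s)\psi\ra|^2\le C\ell/(\sigma s)$.
\end{lemm}

\begin{proof}
Write $\la\psi,U(s)\psi\ra=\la\psi_-,Z\psi_+\ra$, with $\psi_\pm=U_0(\pm s/2)\psi$. Here $Z$ is the propagator from $-s/2$ to $s/2$ of $i\partial_\tau Z=\sigma U_0(-\tau)VU_0(\tau)Z$. We solve this equation near $S^*M$ in the class of symbols losing $\hbar^{-1/2+\delta/2}$ per derivative~\cite[Ch.~4 and 14]{Zw}. Each successive transport equation gains $\hbar\sigma^2$, up to powers of $\ell$. Up to a negligible error, $v:=Z\psi_+$ is thus obtained by applying to $\psi_+$ the left quantization of
$$e^{-i\sigma\mu_{x,\xi}(V)}b(x,\xi),\qquad\mu_{x,\xi}(V):=\int_{-s/2}^{s/2}V(G^\tau(x,\xi))\,d\tau,$$
where $b$ is a polynomial in $V$, supported in $1/2\le|\xi|\le2$.

We claim that $\|\mu_{x,\xi}-\mu_{x',\xi'}\|_*\ge cs\,d(x,x')$. We apply \eqref{e:gevrey} to finitely many fixed test functions. If $d(x,x')\geq c_0$, bump functions suffice. Otherwise we use the three coordinates of the hyperboloid, cut off outside a fixed ball. Their integrals against $\mu_{x,\xi}$ form the vector $2|\xi|^{-1}\sinh(s|\xi|/2)\,x$. This vector determines $x$ with a Lipschitz constant $\cO(1/s)$, which proves the claim.

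By \eqref{e:gauss}, $\IE\,v(x)\overline{v(x')}$ is negligible when $d(x,x')\ge\tau:=C\ell/(\sigma s)$. On the remaining pairs, we use the inequality $2|\psi_-(x)v(x)\psi_-(x')v(x')|\le|\psi_-(x)v(x')|^2+|\psi_-(x')v(x)|^2$. Up to a negligible error, this gives
$$\IE|\la\psi_-,v\ra|^2\le\sup_{x'}\|\psi_-\|_{L^2(B(x',\tau))}^2 .$$
A spectral cluster has mass $\cO(\tau)$ in any ball of radius $\tau\ge\hbar$~\cite{So}, and the lemma follows.
\end{proof}

Bounding an indicator function by a Fej\'er kernel, one has
$$\cE(\varphi,\psi)\le C\hbar^{-\kappa}\int_0^{\hbar^\kappa}|\la\varphi,U(s)\varphi\ra|\,|\la\psi,U(s)\psi\ra|\,ds .$$
If $\psi$ is a spectral cluster, so is $\varphi=U_0(t)\psi$. By lemma~\ref{l:short},
$$\IE\,\cE(\varphi,\psi)\le C\hbar^{-\kappa}\int_0^1\min\Big\{1,\frac\ell{\sigma s}\Big\}\,ds\le\hbar^{-2\kappa}/\sigma.$$
Proposition~\ref{p:moments} with $k=1$ now gives part (2) of theorem~\ref{t:sat}.

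\subsection{Pointwise bounds}

Since $\cE\le1$, proposition~\ref{p:moments} with large $k$ and Markov's inequality give $\F(\psi,t)\le\hbar^{1-6\kappa}$ with probability $1-\cO(\hbar^\infty)$.

Let $\chi_1\in\mathcal C_c^\infty(\IR)$ be equal to $1$ near $[1/4,1]$. By the functional calculus, the spectral mass of $\psi$ for $P$ outside $[1/4,1]$ is negligible, and $U(t)\psi$ differs negligibly in $L^\infty$ from $v:=\chi_1(P_0)U(t)\psi$. One has $v(x)=\la\varphi_x,U(t)\psi\ra$, where $\varphi_x=\chi_1(P_0)\delta_x$ has norm $\cO(\hbar^{-1})$.

A spectral projector of $P$ on a window of width $\hbar$ near $[1/4,1]$ maps $L^2$ to $L^\infty$ with norm $\cO(\hbar^{-1/2})$~\cite[Ch.~7]{Zw}. This is uniform, because $\eps V$ is small in $\mathcal C^n$. As $\chi_1(P_0)$ is bounded on $L^\infty$, we get $\cE(\varphi_x,\psi)\le C\hbar^{-1-\kappa}$. By homogeneity, proposition~\ref{p:moments} gives $\IE|v(x)|^{2k}\le C_k\hbar^{-6\kappa k}$.

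We integrate in $x$ and use Bernstein's inequality $\|v\|_\infty\le C\hbar^{-1/k}\|v\|_{2k}$. For large $k$, this yields $\|v\|_\infty\le\hbar^{-4\kappa}$ with probability $1-\cO(\hbar^\infty)$. Finally, $\F(\psi,t)$ and $\|v\|_\infty$ are Lipschitz in $t$ with constant $\hbar^{-C}$. A union bound over a net of times completes the proof of theorem~\ref{t:sat}.

\section{Decay under strong perturbations}\label{s:strong}

In this section $M$ is arbitrary and $\eps/\sqrt\hbar\to\infty$. Let $p_0=|\xi|^2/2$, let $G^t$ be its flow on $T^*M$, and set $W(t):=U_0(-t)U(t)$. Over a time $\sqrt\hbar/\eps$, the perturbation translates phase space by about $\sqrt\hbar$. The translations produced at different times do not commute, and we show that no state can overlap with its image under many of them.

\begin{lemm}\label{l:strong}
Let $\mathcal C\subset T^*M$ be a compact set over which $dV\neq0$. There exists $\tau_0>0$ such that
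$$\int_0^{\tau_0}|\la\psi,W(t)\varphi\ra|^2dt\longrightarrow0$$
for all families $\psi,\varphi$ of norm at most $1$ with $\psi$ microlocalized in $\mathcal C$.
\end{lemm}

\begin{proof}
One has $\{V,V\circ G^\tau\}=\pm\tau|dV|^2+\cO(\tau^2)$. We can therefore choose $\tau_0,c>0$ such that
\begin{equation}\label{e:bracket}
|\{V\circ G^t,V\circ G^{t'}\}|\ge2c|t-t'|\quad\text{on }\mathcal C,\qquad t,t'\in[0,\tau_0].
\end{equation}
Fix $R>0$. We write $\Av$ for normalized averages over $t,t'\in[0,\tau_0]$ and $k,k'\in[0,R]$. Set $\mathsf s=\sqrt\hbar/\eps\to0$ and $Z_{t,k}=W(t+k\mathsf s)W(t)^*$.

\emph{Step 1: reduction to increments.} For a family of vectors $v_a$, comparing the operator norm and the Hilbert--Schmidt norm of $\Av_a|v_a\ra\la v_a|$ gives
\begin{equation}\label{e:bessel}
\big(\Av_a|\la v_a,\varphi\ra|^2\big)^2\le\Av_{a,b}|\la v_a,v_b\ra|^2 .
\end{equation}
Shifting $t$ by $k\mathsf s$ changes our averages by $o(1)$. Apply \eqref{e:bessel} to $v_k=W(t+k\mathsf s)^*\psi$, for which $\la v_k,v_{k'}\ra=\la\psi,Z_{t+k'\mathsf s,k-k'}\psi\ra$. Then apply it to $v_{t,k}=Z_{t,k}\psi$. This yields
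\begin{equation}\label{e:twice}
\big(\Av_t|\la\psi,W(t)\varphi\ra|^2\big)^4\le4\Av_{t,t',k,k'}|\la Z_{t,k}\psi,Z_{t',k'}\psi\ra|^2+o(1).
\end{equation}

\emph{Step 2: commutation relations.} Let $\chi_1\in\mathcal C_c^\infty(\IR,\IR)$ be equal to $1$ near $p_0(\mathcal C)$, and set
$$B(t):=U_0(-t)\chi_1(P_0)V\chi_1(P_0)U_0(t).$$
By Egorov's theorem, this is a smooth family of pseudodifferential operators, with principal symbol $V\circ G^t$ near $\mathcal C$. Since $\mathsf s\to0$, the state $Z_{t,k}\psi$ is microlocalized where $\chi_1\circ p_0=1$. Up to $\cO(\hbar^\infty)$ in \eqref{e:twice}, we may thus redefine $Z_{t,k}$ as the unitary solution of
$$i\partial_kZ_{t,k}=\hbar^{-1/2}B(t+k\mathsf s)Z_{t,k},\qquad Z_{t,0}=1.$$
Fix $t\neq t'$. Write $Z=Z_{t,k}$, $Z'=Z_{t',k'}$, $B'=B(t'+k'\mathsf s)$, and let $\Omega=\frac i\hbar[B(t),B(t')]$, which is selfadjoint. For a compactly microlocalized pseudodifferential operator $A$,
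$$\partial_k(Z^*AZ)=i\hbar^{-1/2}Z^*[B(t+k\mathsf s),A]Z=\cO(\sqrt\hbar).$$
Hence $\Omega$ commutes with $Z$, and likewise with $Z'$, up to $o(1)$ in norm. Taking $A=B'$, we then get $Z^*B'Z=B'+k\sqrt\hbar\,\Omega+o(\sqrt\hbar)$. So $Y=Z^*Z'Z$ solves
$$i\partial_{k'}Y=(\hbar^{-1/2}B'+k\Omega+o(1))\,Y.$$
By Duhamel's formula, $Y=Z'e^{-ikk'\Omega}+o(1)$, that is,
$$Z^*Z'=Z'e^{-ikk'\Omega}Z^*+o(1).$$

\emph{Step 3: cancellation.} We use this relation in one of the two factors of $|\la Z\psi,Z'\psi\ra|^2$. With $\Psi_k=Z\psi\otimes Z^*\psi$ and $\Psi'_{k'}=Z'\psi\otimes Z'^*\psi$, we obtain
$$|\la Z\psi,Z'\psi\ra|^2=\la\Psi_k,(1\otimes e^{ikk'\Omega})\Psi'_{k'}\ra+o(1).$$
By \eqref{e:bracket}, $\phi(\Omega)\psi=o(1)$ for every continuous $\phi$ supported in $(-2c|t-t'|,2c|t-t'|)$. As $\phi(\Omega)$ asymptotically commutes with $Z$, we may restrict to the spectral subspace $|\Omega|\ge c|t-t'|$. For real $\omega\neq0$, the kernel $e^{ikk'\omega}$ defines an operator of norm $(2\pi/|\omega|)^{1/2}$ on $L^2(\IR)$. By the spectral theorem,
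$$\limsup_{\hbar\to0}\ \Av_{k,k'}|\la Z_{t,k}\psi,Z_{t',k'}\psi\ra|^2\le\frac1R\Big(\frac{2\pi}{c|t-t'|}\Big)^{1/2}.$$
By Fatou's lemma, the upper limit of \eqref{e:twice} is $\cO(1/R)$. We conclude by letting $R\to\infty$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t:decay}]
One has $\F(\psi,t_0+t)=|\la U_0(t_0)\psi,W(t)U(t_0)\psi\ra|^2$, and $U_0(t_0)$ preserves the range of $\mathbf 1_{[E_1,E_2]}(P_0)$. Covering $I$ by unit intervals, it is enough to show that
$$\mathcal J:=\int_0^1|\la\psi,W(t)\varphi\ra|^2dt\longrightarrow0$$
for arbitrary normalized families $\psi,\varphi$, with $\psi$ in this range.

Let $\phi\in\mathcal C^\infty(M,[0,1])$ be equal to $1$ near $\{dV=0\}$. Let $\mathcal C$ be the part of $p_0^{-1}([E_1,E_2])$ which lies over the support of $1-\phi$, and let $n\ge1/\tau_0$. On the interval $[j/n,(j+1)/n]$, split $U_0(j/n)\psi$ by means of $\phi$ and $1-\phi$. Lemma~\ref{l:strong} applies to the second piece. By Egorov's theorem and the sharp G\aa rding inequality,
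$$\limsup_{\hbar\to0}\mathcal J\le\limsup_{\hbar\to0}\frac2n\sum_{j=0}^{n-1}\|\phi\,U_0(j/n)\psi\|^2\le\max_{E_1\le p_0\le E_2}\ \frac2n\sum_{j=0}^{n-1}\phi^2\circ G^{j/n}.$$
As $n\to\infty$, the right-hand side tends to $2\max\int_0^1\phi^2\circ G^s\,ds$. Finally, let $\phi$ decrease to the indicator function of $\{dV=0\}$. By the assumption on $V$ and Dini's theorem, this maximum tends to $0$.
\end{proof}

\end{document}
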